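\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\Sb}{\mathbb S}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Cross-sections for Weyl chamber flows]{Structure of cross-sections for Weyl chamber flows associated to cocompact lattices}
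\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend the reduction theory and Markov coding of cocompact Fuchsian groups to cocompact lattices in semisimple Lie groups of any rank. Every such lattice has a cross-section, made of finitely many products of boundary sets, for which finitely many local rules give an almost everywhere one-to-one coding of the Weyl chamber flow. For irreducible lattices in $PSL(2,\R)^k$ the cross-section is a finite union of boxes and the coding is at most $4^k$-to-one. If $k\ge2$, each compact flat has exactly one code. We also show that for irreducible lattices of rank at least two, no cross-section with reasonable boundary carries a $\Z^k$-structure, as A.~Katok expected.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group of real rank $k\ge1$, with trivial center and without compact factors, and let $\G\subset G$ be a cocompact lattice, possibly with torsion. Fix opposite minimal parabolic subgroups $P^-$ and $P^+$, and write $P^-\cap P^+=MA$, where $M$ is compact and $A=\exp\fa\cong\R^k$ is split. The \emph{Weyl chamber flow} is the right action of $A$ on $\G\backslash G/M$. Put $\B^\pm=G/P^\pm$. The space of \emph{oriented flats}
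\[
\X=G/MA\subset\B^-\times\B^+
\]
is the open set of opposite pairs $\xi=(x,y)$. The orbits of the flow correspond to the $\G$-orbits in $\X$.

For $G=PSL(2,\R)$ we have $\X=\Sb\times\Sb\setminus\Delta$, where $\Sb$ is the circle and $\Delta$ the diagonal, and the flow is the geodesic flow. Bowen and Series \cite{BS} associated to $\G$ a Markov map of $\Sb$. For surface groups, Adler and Flatto \cite{AF} described a domain $\Omega\subset\X$, made of finitely many rectangles, on which the natural extension $F$ of this map is bijective. Katok and Ugarcovici \cite{KU} proved, in connection with a conjecture of Zagier, that such a domain exists and is a global attractor for an open set of deformations of the map. Groups with cusps are treated in \cite{AKU}. The geodesics in $\Omega$ are called \emph{reduced}. The Bowen--Series picture has three features:
\begin{enumerate}
\item the reduced geodesics form a finite union of rectangles;
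\item the codes of geodesics are described by finitely many local rules;
\item the successive reduced positions of a geodesic are numbered by $\Z$, through the iterates of $F$.
\end{enumerate}

It has long been asked what remains of this picture when $k\ge2$; see \cite[Section 6]{G} and \cite[Problem 6.15]{H}. A.~Katok \cite{K2} singled out the main difficulty. The returns of an orbit to a cross-section form a discrete subset of $\R^k$ with no natural $\Z^k$-structure, and he considered it likely that no reasonable such structure exists. Pohl \cite{P} constructed a coding for direct products of Schottky surfaces. Multidimensional shifts of finite type are known to code Cartan actions on $p$-adic homogeneous spaces \cite{Moz} and certain $\Z^d$-actions on compact groups \cite{ES}, where the acting group supplies the lattice. We know of no earlier coding of finite type for an irreducible cocompact lattice of real rank at least two.

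We show that (1) and (2) survive in every rank, while (3) does not. Since there is no lattice to index the symbols, we index them by $\G$ itself.

\medskip
\noindent\textbf{Notations.} We fix Riemannian metrics on $\B^\pm$ and use the maximum metric $d$ on their product. Balls are denoted by $B(y,r)$, Riemannian volume by $m$, and the $t$-neighborhood of a set $Z$ by $\mathcal N_t(Z)$. A relatively compact subset $U$ of a manifold is \emph{tame} if $m(\mathcal N_t(\partial U))=O(t^\alpha)$ as $t\to0$, for some $\alpha>0$. Sets with piecewise smooth boundary are tame.
\medskip

A \emph{cross-section} is a relatively compact set $\Omega\subset\X$ with $\G\cdot\Int\Omega=\X$. A \emph{marking} of $\Omega$ is a finite family $\U$ of Borel sets whose union is $\Omega$. The \emph{type} and the \emph{code} of a flat $\xi$ are
\[
\tau(\xi)=\{U\in\U:\xi\in U\},\qquad c_\xi(\g)=\tau(\g\xi)\quad(\g\in\G).
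\]
A \emph{configuration} is any map $c$ from $\G$ to the set of subsets of $\U$, and its support is $\supp c=\{\g:c(\g)\ne\emptyset\}$. Thus $\supp c_\xi$ consists of the elements of $\G$ that reduce $\xi$. Configurations carry the product topology and the action $(gc)(\g)=c(\g g)$, for which $c_{g\xi}=gc_\xi$.

\begin{defn}\label{def:adm}
Let $S,W\subset\G$ be finite sets containing $1$. A configuration $c$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\supp c$ is nonempty and $S$-connected: any two of its elements are joined in $\supp c$ by a chain $\g_0,\dots,\g_n$ with $\g_{i+1}\in S\g_i$;
\item[(ii)] for every $\g\in\supp c$ there is $\eta\in\Omega$ such that $c(w\g)=c_\eta(w)$ for all $w\in W$.
\end{enumerate}
Let $\Sigma$ be the space of admissible configurations. The marking is \emph{Markov} if, for some $S$ and $W$, all codes are admissible and there is a continuous, proper, $\G$-equivariant map $\pi:\Sigma\to\X$ such that $\pi(c_\xi)=\xi$ for all $\xi$, and $\pi^{-1}(\xi)=\{c_\xi\}$ for all $\xi$ in a residual set of full measure.
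\end{defn}

Condition (ii) is a finite list of allowed patterns. In rank one the support runs along a geodesic, and (ii) amounts to a list of allowed words. In every rank, a Markov marking presents the Weyl chamber flow as an almost one-to-one factor of a special flow over $\Sigma$ (Remark \ref{rem:flow}).

\begin{thm}[Main Result]\label{thm:main}
Every cocompact lattice $\G\subset G$ has a cross-section with a Markov marking whose members are rectangles $U^-\times U^+$, where $U^\pm\subset\B^\pm$ are tame open sets.
\end{thm}

For products of hyperbolic planes we obtain more. Here $\X=(\Sb\times\Sb\setminus\Delta)^k$, and a \emph{box} is a product of $2k$ arcs.

\begin{thm}[Finite Rectangular Structure]\label{thm:planes}
Let $\G$ be an irreducible cocompact lattice in $PSL(2,\R)^k$. There are a cross-section $\Omega$ that is a finite union of boxes, a Markov marking of $\Omega$, and countable sets $\Theta_1,\dots,\Theta_{2k}\subset\Sb$ with the following properties.
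\begin{enumerate}
\item If exactly $r$ of the coordinates of $\xi$ lie in the corresponding sets $\Theta_\nu$, then $\#\pi^{-1}(\xi)\le2^r$. In particular, $\pi$ is at most $4^k$-to-one.
\item If $k\ge2$ and the orbit of the flow determined by $\xi$ is compact, then $r=0$.
\end{enumerate}
\end{thm}

Call a configuration \emph{periodic} if its support is finite modulo its stabilizer in $\G$. The next statement is the analog of Gauss's description of classes of indefinite binary forms by cycles of reduced forms, with tori in place of cycles.

\begin{cor}\label{cor:periodic}
In Theorem \ref{thm:planes}, let $k\ge2$. The map $\xi\mapsto c_\xi$ induces a bijection from the compact orbits of the Weyl chamber flow onto the $\G$-classes of periodic admissible configurations, and $\xi$ and $c_\xi$ have the same stabilizer.
\end{cor}

We now turn to feature (3).

\begin{defn}\label{def:lattice}
A \emph{lattice structure} on a cross-section $\Omega$ is a function $n(\g,\xi)\in\Z^d$, for some $d\ge1$, defined whenever $\xi,\g\xi\in\Omega$, such that
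\begin{enumerate}
\item[(i)] $n(\g'\g,\xi)=n(\g',\g\xi)+n(\g,\xi)$ almost everywhere;
\item[(ii)] for each $\g$, the function $n(\g,\cdot)$ takes finitely many values, each on a tame set;
\item[(iii)] for almost every $\xi$, the map $\g\mapsto n(\g,\xi)$ is finite-to-one.
\end{enumerate}
\end{defn}

For example, let $F_1,\dots,F_d$ be commuting bijections of $\Omega$, each given by elements of $\G$ on finitely many tame pieces. Suppose that they generate a free $\Z^d$-action, and that $\g\xi=F_1^{n_1}\cdots F_d^{n_d}\xi$ whenever $\xi,\g\xi\in\Omega$, with exponents bounded in terms of $\g$. Then the exponents define a lattice structure.

\begin{thm}[No Lattice Structure]\label{thm:nolattice}
If $\G$ is irreducible and $k\ge2$, then no cross-section has a lattice structure.
\end{thm}

Some regularity has to be assumed in such a statement, because every free measure-preserving $\R^k$-action is measurably a special action over a $\Z^k$-action \cite{K1}.

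Our proofs use several classical ideas. The map $\pi$ comes from a combinatorial form of shadowing for normally hyperbolic foliations (compare \cite{HPS}). Configurations on a group are used to code boundaries of hyperbolic groups in \cite{CP}. The sets $U^\pm$ are built by an iteration in the spirit of Sinai \cite{Si} and Bowen \cite{Bo}, and cutting along leaves of a periodic orbit goes back to Adler and Weiss \cite{AW}. Theorem \ref{thm:nolattice} applies the higher rank trick of Katok and Spatzier \cite{KS} to discontinuous cocycles. The main work lies in making the code unique without a return map. For Theorem \ref{thm:planes} this is done along \emph{singular} directions of the flat, using elements of $\G$ that are hyperbolic in one factor and elliptic in all the others.

We do not know whether the fibers of $\pi$ can be made finite for groups such as $SL(3,\R)$. Non-cocompact lattices are not treated here.

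\subsection*{Organization of the paper}
In Section \ref{s:shadow} we construct $\pi$ for every sufficiently fine marking. In Section \ref{s:construction} we construct $\Omega$ and its marking for products of hyperbolic planes, and in Section \ref{s:markov} we prove Theorem \ref{thm:planes} and Corollary \ref{cor:periodic}. Theorem \ref{thm:main} is proved in Section \ref{s:general} and Theorem \ref{thm:nolattice} in Section \ref{s:lattice}. The Appendix contains the contraction estimates.

\section{Reduced flats and shadowing}\label{s:shadow}

The principal $A$-bundle $G/M\to\X$ has a smooth section. It gives coordinates $G/M=\X\times\fa$ in which $A$ acts by translations of $\fa$ and
\[
g(\xi,t)=(g\xi,\,t-\beta(g,\xi)),\qquad \beta(g'g,\xi)=\beta(g',g\xi)+\beta(g,\xi),
\]
with $\beta$ smooth. One should think of $\beta(\g,\xi)$ as the position of $\g$ in the flat $\xi$.

Since $\G$ is cocompact, there are a compact set $K_0\subset\X$ and $D>0$ such that for all $\xi\in\X$ and $t\in\fa$,
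\begin{equation}\label{eq:dense}
\text{some }\g\in\G\text{ satisfies }\g\xi\in K_0\text{ and }|\beta(\g,\xi)-t|\le D.
\end{equation}
We enlarge $K_0$ so that it projects onto both $\B^-$ and $\B^+$. Let $K\subset\X$ be a compact neighborhood of $K_0$, and choose $\rho>0$ so that the closed $\rho$-neighborhood $K^\rho$ of $K$ lies in $\X$. Since $\G$ is discrete, the sets
\[
S(r)=\{\g\in\G:\ \xi,\g\xi\in K\text{ and }|\beta(\g,\xi)|\le r\text{ for some }\xi\}
\]
are finite. We put $S=S(2D+1)$.

Fix a unit vector $H$ in the open Weyl chamber for which $\exp H$ has the attracting fixed point $eP^+\in\B^+$. For $T>0$, call $s\in\G$ a \emph{$T$-step at $\xi$} if $\xi,s\xi\in K$ and $|\beta(s,\xi)-TH|\le D$. The following lemma is proved in the Appendix.

\begin{lem}\label{lem:step}
There are a constant $C$ and a function $\lambda(T)$, tending to $0$ as $T\to\infty$, with the following properties. Let $s$ be a $T$-step at $(x,y)$, and write $s(x,y)=(x',y')$.
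\begin{enumerate}
\item[(i)] The map $s^{-1}$ is $\lambda(T)$-Lipschitz on $B(y',\rho)$, and its Jacobians at any two points of this ball differ by a factor at most $C$.
\item[(ii)] The map $s$ is $\lambda(T)$-Lipschitz on $\{z\in\B^-:(z,y)\in K^\rho\}$.
\item[(iii)] For given $T$ and $z\in\B^+$, at most $C$ elements $s$ are $T$-steps at some point and satisfy $sz\in B(y',\rho)$.
\end{enumerate}
\end{lem}

Exchanging $P^+$ with $P^-$, and $H$ with $-H$, gives a \emph{mirror} statement with the roles of $x$ and $y$ reversed. The same holds for the arguments below.

\begin{lem}\label{lem:chain}
If $\g\xi,\g'\xi\in K$, then $\g$ and $\g'$ are joined by an $S$-chain of at most $|\beta(\g,\xi)-\beta(\g',\xi)|+1$ steps, all of whose intermediate elements send $\xi$ into $K_0$.
\end{lem}
\begin{proof}
Divide the segment between the two positions into pieces of length at most $1$, and apply \eqref{eq:dense} at the division points.
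\end{proof}

A marking is \emph{adapted to $K$} if $K_0\subset\Int\Omega$, $\overline\Omega\subset\Int K$, and the members of diameter less than $\rho/2$ cover $\Omega$.

\begin{prop}\label{prop:shadow}
Let $\U$ be adapted to $K$, let $\e>0$, and let $W_0\subset\G$ be a finite set containing $1$. There is a finite set $W$ for which all codes are admissible and there is a continuous, proper, equivariant map $\pi:\Sigma\to\X$ with $\pi(c_\xi)=\xi$. Moreover, if $c\in\Sigma$ and $\xi=\pi(c)$, then
\begin{enumerate}
\item[(a)] $\{\g:\g\xi\in K_0\}\subset\supp c\subset\{\g:\g\xi\in K\}$;
\item[(b)] whenever $\g\xi\in K$, there is $\eta\in\X$ with $d(\eta,\g\xi)<\e$ and $c(w\g)=\tau(w\eta)$ for all $w\in W_0$.
\end{enumerate}
\end{prop}

We call $\eta$ in (b) a \emph{local model} of $c$ at $\g$.

\begin{proof}
Codes are admissible for every $W$, by Lemma \ref{lem:chain}. We may assume that $2\e$ is less than the distance from $K_0$ to the complement of $\Omega$.

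First note that for every $T'>0$,
\begin{equation}\label{eq:expansive}
\eta\in\Omega,\quad c_\eta=c_{\eta'}\text{ on }S(T'+D)\quad\Longrightarrow\quad d(\eta,\eta')\le\lambda(T')\rho.
\end{equation}
Indeed, choose a $T'$-step $s$ at $\eta$ with $s\eta\in K_0$. The points $s\eta$ and $s\eta'$ have the same nonempty type, so their distance is less than $\rho/2$. Lemma \ref{lem:step}(i) bounds the distance between the $y$-coordinates of $\eta$ and $\eta'$, and its mirror does the same for the $x$-coordinates.

We choose constants in the following order. Let $L\ge1$ be a Lipschitz constant for the elements of $S$ on $\B^\pm$, and let $n\ge\max_{S\times K}|\beta|+2D+2$ be an integer. Choose $T$ so that $\lambda=\lambda(T)$ satisfies $\lambda nL^n\le1/2$, and put $W_1=S^n\,S(T+D)\,S$. Let $\delta>0$ be small in terms of these data, $\e$ and $\U$, as required below. By \eqref{eq:expansive} there is a finite set $V\ni1$ such that points of $\Omega$ whose codes agree on $V$ are at distance less than $\delta$. Put $W=VW_1\cup W_0S$.

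Let $c\in\Sigma$ and $E=\supp c$. For each $\g\in E$ choose $\eta_\g=(x_\g,y_\g)\in\Omega$ as in Definition \ref{def:adm}(ii). For $\g\in E$ and $u\in W_1$ we have
\begin{equation}\label{eq:pseudo}
u\g\in E\iff u\eta_\g\in\Omega,\qquad\text{and in that case}\quad d(u\eta_\g,\eta_{u\g})<\delta,
\end{equation}
because both points then have the code $v\mapsto c(vu\g)$ on $V$.

\medskip
\noindent\textbf{Step 1: limits along forward paths.} For $\g\in E$ choose a $T$-step $s_\g$ at $\eta_\g$ with $s_\g\eta_\g\in K_0$, and put $\sigma\g=s_\g\g\in E$. By \eqref{eq:pseudo} and Lemma \ref{lem:step}(i), the map $(z_\g)\mapsto(s_\g^{-1}z_{\sigma\g})$ sends $\prod_{\g\in E}\overline B(y_\g,\delta)$ into itself and is a contraction for the supremum metric. Its fixed point $(\hat y_\g)$ satisfies
\[
d(\hat y_\g,y_\g)\le\delta,\qquad s_\g\hat y_\g=\hat y_{\sigma\g}.
\]

\noindent\textbf{Step 2: all paths have the same limit.} Put
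\[
e=\sup\{d(u\hat y_\g,\hat y_{u\g}):u\in S,\ \g,u\g\in E\}\le(L+2)\delta .
\]
Let $u\in S$, and let $\g$ and $\g'=u\g$ belong to $E$. The elements $s_\g$ and $s_{\g'}u$ lie in $W_1$ and send $\eta_\g$ into $\Omega$. For small $\delta$ we have $|\beta(s_{\g'},u\eta_\g)-TH|\le D+1$, since $u\eta_\g$ is $\delta$-close to $\eta_{\g'}$. So the positions of $s_\g$ and $s_{\g'}u$ in the flat $\eta_\g$ differ by at most $n-1$. By Lemma \ref{lem:chain} they are joined by an $S$-chain of at most $n$ steps, whose elements lie in $W_1$ and send $\eta_\g$ into $\Omega$. By \eqref{eq:pseudo}, its right translate by $\g$ is a chain in $E$ from $\sigma\g$ to $\sigma\g'$. Hence, with $v=s_{\g'}us_\g^{-1}$,
\[
d(v\hat y_{\sigma\g},\hat y_{\sigma\g'})\le nL^ne.
\]
For small $\delta$ both points lie in $B(s_{\g'}y_{\g'},\rho)$. Applying $s_{\g'}^{-1}$ gives $d(u\hat y_\g,\hat y_{\g'})\le\lambda nL^ne$. Thus $e\le e/2$, and $e=0$.

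Since $E$ is $S$-connected, $y=\g^{-1}\hat y_\g$ does not depend on $\g\in E$. The mirror argument gives $x\in\B^-$. The pair $\xi=(x,y)$ satisfies
\begin{equation}\label{eq:shadow}
d(\g\xi,\eta_\g)\le\delta\qquad(\g\in E).
\end{equation}
For small $\delta$ this implies $\g\xi\in K$, and in particular $\xi\in\X$.

\medskip
\noindent\textbf{Step 3: properties (a) and (b).} Suppose that $\g\in E$, $u\in S$ and $u\g\xi\in K_0$. Then $u\eta_\g$ is within $L\delta$ of $K_0$, so it lies in $\Omega$, and $u\g\in E$. With Lemma \ref{lem:chain}, this proves (a). If $\g\xi\in K$, then by \eqref{eq:dense} we can write $\g=u\g_0$ with $u\in S$ and $\g_0\xi\in K_0$. The point $\eta=u\eta_{\g_0}$ satisfies (b), provided that $L\delta<\e$.

\medskip
\noindent\textbf{Step 4: the map $\pi$.} Let $\xi$ and $\xi'$ be obtained in this way from $c$ and $c'$. Suppose that $\g\in\supp c$ and that $c=c'$ on $S(T'+D)\g$. Choose a $T'$-step $s$ at $\g\xi$ with $s\g\xi\in K_0$. By (a) and \eqref{eq:shadow}, the points $s\g\xi$ and $s\g\xi'$ are within $\rho/2+2\delta<\rho$ of each other. As in \eqref{eq:expansive} we get $d(\g\xi,\g\xi')\le\lambda(T')\rho$. Therefore $\pi(c)=\xi$ is independent of all choices, and $\pi$ is continuous and equivariant. For $c=c_\xi$ we may take $\eta_\g=\g\xi$, so $\pi(c_\xi)=\xi$.

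Finally, suppose that $c_i\in\Sigma$ and $\pi(c_i)\to\xi$ in $\X$. Pass to a subsequence converging pointwise to a configuration $c$. By (a), (b) and the assumption on $\e$, the inclusions (a) hold for $c$ and $\xi$. So $\supp c$ is $S$-connected by Lemma \ref{lem:chain}. Condition (ii) of Definition \ref{def:adm} passes to the limit. Thus $c\in\Sigma$, and $\pi$ is proper.
\end{proof}

\begin{rem}\label{rem:flow}
Let $\G$ act on $\Sigma\times\fa$ by $\g(c,t)=(\g c,\,t-\beta(\g,\pi c))$. The quotient is compact, and $\fa$ acts on it by translations. The map $\pi\times\mathrm{id}$ induces a factor map from this special flow onto the Weyl chamber flow, whose fibers are no larger than those of $\pi$.
\end{rem}

Proposition \ref{prop:shadow} says nothing about the size of the fibers. When $\g\xi$ is close to the boundary of a member of $\U$, a local model may lie on the wrong side of that boundary. We will choose markings for which the correct side is forced by the symbols further along the flat.

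\section{Construction of $\Omega$ for products of hyperbolic planes}\label{s:construction}

In this section and the next, $G=PSL(2,\R)^k$ and $\G$ is irreducible. We write $\g_j$ for the $j$-th component of $\g$, and $\ell_j(\xi)$ for the geodesic defined by the $j$-th pair of coordinates of $\xi$. We measure distances by the maximum of the arc-length distances between coordinates. This is allowed, since Section \ref{s:shadow} applies to any metric that is bi-Lipschitz equivalent to a Riemannian one.

We use three standard facts. Each projection $\g\mapsto\g_j$ is injective \cite[Corollary 5.21]{R}. No $\g_j$ is parabolic, since elements of a cocompact lattice have closed conjugacy classes. Finally, the diagonal subgroup $(a_t)$ of any one factor is mixing on $\G\backslash G$ \cite{Moo}. Consequently, for nonempty open sets $O,O'\subset G$,
\begin{equation}\label{eq:mixing}
\G\cap O'a_tO^{-1}\ne\emptyset\quad\text{for all large }t.
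\end{equation}

\begin{lem}\label{lem:h}
For each $j$ there is $h\in\G$ such that $h_j$ is hyperbolic, all other components of $h$ are elliptic, and $h$ generates the stabilizer in $\G$ of the repelling fixed point $p$ of $h_j$.
\end{lem}
\begin{proof}
In \eqref{eq:mixing}, take $a_t$ in the $j$-th factor and $O$ a small neighborhood of $1$. Take $O'$ a small neighborhood of an element whose $j$-th component is trivial and whose other components are nontrivial rotations. For large $t$ we obtain $h$ with the first two properties.

The commutator of two elements of the stabilizer $\G_p$ has a parabolic or trivial $j$-th component, so it is trivial. Hence $\G_p$ is a discrete subgroup of the centralizer of $h$, which is isomorphic to $\R\times SO(2)^{k-1}$. Its projection to $\R$ is injective and has discrete image. So $\G_p$ is cyclic, and we replace $h$ by the generator for which $p$ is repelling.
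\end{proof}

Fix such an element for each $j$. Identify the $j$-th circle with $\R\cup\{\infty\}$, preserving orientation, so that this element acts by $u\mapsto\mu u$ with $\mu>1$. Denote the resulting $2k$ coordinates on $\X$ by $u_1,\dots,u_{2k}$. When an index $\nu$ is fixed, we use the following notation:
\begin{itemize}
\item $j$ is the factor to which $u_\nu$ belongs, and $u_{\bar\nu}$ is the other endpoint of $\ell_j$;
\item $h$ and $\mu$ are the element and the multiplier chosen for this factor;
\item $z_i$ is the fixed point of $h_i$ in the hyperbolic plane, for $i\ne j$.
\end{itemize}
Let $\Theta_\nu$ be the $\G$-orbit of $0$ in the $j$-th circle. Define the compact set
\[
C_\nu=\{\xi:\ |u_\nu|\le\mu,\quad 2\mu\le|u_{\bar\nu}|\le\infty,\quad \dist(\ell_i,z_i)\le1\text{ for all }i\ne j\}.
\]
The last conditions are $h$-invariant, so
\begin{equation}\label{eq:core}
\xi\in C_\nu,\quad|u_\nu(\xi)|\le1\quad\Longrightarrow\quad h\xi\in C_\nu .
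\end{equation}

From now on, boxes are products of half-open arcs $(a,b]$ and have closure in $\X$. A \emph{$\nu$-face} of a box $Q$ is the subset of $\overline Q$ on which $u_\nu$ equals one of the two endpoints of the $\nu$-th arc. We call $Q$ \emph{good} if for every $\nu$ and every $\nu$-face $\Phi$ there is $g_\Phi\in\G$ with
\[
g_\Phi\Phi\subset\Int C_\nu\cap\{u_\nu=0\}.
\]

\begin{lem}\label{lem:good}
Every $\xi\in\X$ lies in the interior of arbitrarily small good boxes.
\end{lem}
\begin{proof}
Choose points $w_i\in\ell_i(\xi)$, and a compact neighborhood $R\subset\X$ of $\xi$ on which $\dist(\ell_i,w_i)<1/2$ for all $i$. Fix $\nu$. Consider the points $\g_j(0)$, where $\g\in\G$ satisfies $\dist(\g_iz_i,w_i)<1/2$ for all $i\ne j$. We claim that they are dense in the $j$-th circle.

To see this, choose $g,g'\in G$ so that $g_i'g_i^{-1}z_i=w_i$ for $i\ne j$, the point $g_j^{-1}(0)$ is not the repelling point of $a_t$, and $g_j'$ sends the attracting point of $a_t$ to a prescribed point. Now apply \eqref{eq:mixing} to small neighborhoods of $g$ and $g'$.

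For such a $\g$, the set $\g^{-1}(R\cap\{u_\nu=\g_j(0)\})$ is a compact subset of
\[
\{u_\nu=0,\quad u_{\bar\nu}\ne0,\quad\dist(\ell_i,z_i)<1\text{ for all }i\ne j\}.
\]
A high power of $h$ moves it into $\Int C_\nu$. So every box contained in $R$ whose endpoints lie in these dense sets is good.
\end{proof}

Let $K$ be a compact neighborhood of $K_0\cup C_1\cup\dots\cup C_{2k}$, and let $\rho$ be as in Section \ref{s:shadow}. We use only good boxes of diameter less than $\rho/2$ with closure in $\Int K$. By Lemma \ref{lem:good} there are finite unions $Y_\nu$ and $Z_\nu$ of such boxes with
\begin{equation}\label{eq:YZ}
\begin{aligned}
C_\nu&\subset\Int Y_\nu,&\qquad\overline{Y_\nu}&\subset\{|u_\nu|<2\mu\},\\
C_\nu\cap\{1\le u_\nu\le\mu\}&\subset\Int Z_\nu,&\overline{Z_\nu}&\subset\{1/2<u_\nu<2\mu\}.
\end{aligned}
\end{equation}
Let $\mathcal Q$ consist of the boxes used for all the sets $Y_\nu$ and $Z_\nu$, together with finitely many more whose interiors cover $K_0$. Let $\Omega$ be the union of the boxes in $\mathcal Q$.

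We need $2k$ further sets, whose purpose is to transmit the sign of $u_\nu$ along the powers of $h$. Put
\[
V_\nu=\{\xi:\text{ for some }n\ge0,\ h^n\xi\in Z_\nu\text{ and }h^i\xi\in Y_\nu\text{ for all }0\le i<n\}.
\]
Then
\begin{equation}\label{eq:V}
V_\nu=Z_\nu\cup(Y_\nu\cap h^{-1}V_\nu)\subset\Omega\cap\{0<u_\nu<2\mu\}.
\end{equation}
By \eqref{eq:core} and \eqref{eq:YZ},
\begin{equation}\label{eq:sign}
V_\nu\cap C_\nu=C_\nu\cap\{u_\nu>0\}.
\end{equation}
The marking $\U=\mathcal Q\cup\{V_1,\dots,V_{2k}\}$ is adapted to $K$.

\section{The Markov property for products of hyperbolic planes}\label{s:markov}

\begin{proof}[Proof of Theorem \ref{thm:planes}]
Apply Proposition \ref{prop:shadow} with a set $W_0$ containing $1$, the elements $h$, and the elements $g_\Phi$ for all faces $\Phi$ of the boxes in $\mathcal Q$. Take $\e$ so small that
\begin{itemize}
\item the four inclusions \eqref{eq:YZ} remain true when their left sides are replaced by their $\e$-neighborhoods;
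\item the set $\{-\mu\le u_\nu\le-1\}$ is at distance more than $\e$ from $V_\nu$;
\item for each $\nu$-face $\Phi$, the element $g_\Phi$ maps $\mathcal N_{2\e}(\Phi)$ into $C_\nu$;
\item the two endpoints of each arc used in $\mathcal Q$ are more than $4\e$ apart.
\end{itemize}
Fix $\xi$ and $c\in\pi^{-1}(\xi)$, and put $J=\{\nu:u_\nu(\xi)\in\Theta_\nu\}$. We show that $c$ is determined by $\xi$ and one bit $b_\nu$ for each $\nu\in J$.

Let $v_\nu(\g)$ be $1$ if $V_\nu\in c(\g)$, and $0$ otherwise. Say that $Y_\nu$ (or $Z_\nu$) is \emph{marked} at $\g$ if one of its boxes belongs to $c(\g)$. Applying \eqref{eq:V} to a local model, we obtain
\begin{equation}\label{eq:rec}
v_\nu(\g)=\begin{cases}
1&\text{if $Z_\nu$ is marked at }\g,\\
v_\nu(h\g)&\text{if $Y_\nu$ is marked at $\g$ and $Z_\nu$ is not},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
This also holds when $\g\xi\notin K$, because then $c(\g)=\emptyset$.

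\medskip
\noindent\textbf{Step 1: the bits.} Let $\nu\in J$. By Lemma \ref{lem:h}, the elements $\g$ with $u_\nu(\g\xi)=0$ form a single coset $\{h^n\g_\nu:n\in\Z\}$. The set $Z_\nu$ is marked at none of them. So, by \eqref{eq:rec}, the sequence $v_\nu(h^n\g_\nu)$ is nondecreasing. Let $b_\nu\in\{0,1\}$ be its limit as $n\to+\infty$.

\medskip
\noindent\textbf{Step 2: the signs.} We claim that for every $\nu$, if $\g\xi\in C_\nu$ and $u=u_\nu(\g\xi)$, then
\begin{equation}\label{eq:value}
v_\nu(\g)=\begin{cases}1&\text{if }u>0,\\0&\text{if }u<0,\\ b_\nu&\text{if }u=0.\end{cases}
\end{equation}
If $1\le u\le\mu$, a local model lies in $Z_\nu$, so $v_\nu(\g)=1$. If $-\mu\le u\le-1$, a local model lies outside $V_\nu$, so $v_\nu(\g)=0$.

Let $|u|<1$. Then $Y_\nu$ is marked at $\g$, and $h\g\xi\in C_\nu$ by \eqref{eq:core}. Hence $v_\nu(\g)\ge v_\nu(h\g)$. Equality holds if $u\le0$, because $Z_\nu$ is then unmarked. For $u\ne0$ the claim follows by induction on the least $n\ge0$ with $\mu^n|u|\ge1$. For $u=0$ we get $v_\nu(\g)=v_\nu(h^n\g)$ for all $n\ge0$, so $v_\nu(\g)=b_\nu$.

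\medskip
\noindent\textbf{Step 3: the boxes.} Let $Q\in\mathcal Q$ and $\g\in\G$. We show that $\xi$ and the bits decide whether $Q\in c(\g)$. If $\g\xi\notin K$, or if $\g\xi$ is at distance at least $\e$ from $\overline Q$, then $Q\notin c(\g)$. Otherwise let $\eta$ be a local model at $\g$. We must decide, for each $\nu$, whether $u_\nu(\eta)$ lies in the $\nu$-th arc of $Q$.

If $u_\nu(\g\xi)$ is at distance at least $\e$ from both endpoints of the arc, then it lies in the arc, and so does $u_\nu(\eta)$. If it is within $\e$ of an endpoint $a$, then $\g\xi$ and $\eta$ lie in $\mathcal N_{2\e}(\Phi)$ for the corresponding face $\Phi$. Thus $g_\Phi\g\xi$ and $g_\Phi\eta$ belong to $C_\nu$. Since $g_\Phi$ preserves the orientation of each circle, \eqref{eq:sign} gives
\[
u_\nu(\eta)\text{ lies strictly after }a\iff g_\Phi\eta\in V_\nu\iff v_\nu(g_\Phi\g)=1 .
\]
The last condition is decided by \eqref{eq:value}. As the arcs have the form $(a,b]$, this is the information required.

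\medskip
\noindent\textbf{Step 4: the remaining symbols.} By \eqref{eq:rec} and Step 3, the value $v_\nu(\g)$ is determined unless the second case of \eqref{eq:rec} occurs at $h^n\g$ for every $n\ge0$. If it does, then $|u_\nu(h^n\g\xi)|<2\mu$ for all $n\ge0$. This forces $u_\nu(\g\xi)=0$, and then $v_\nu(\g)=b_\nu$.

\medskip
We have proved that $\#\pi^{-1}(\xi)\le2^{\#J}$, which is (1). The set $J$ is empty outside countably many hypersurfaces, and there $\pi^{-1}(\xi)=\{c_\xi\}$. So the marking is Markov.

If the orbit determined by $\xi$ is compact, the stabilizer $\G_\xi$ is isomorphic to $\Z^k$. It fixes every coordinate of $\xi$, whereas the points of $\Theta_\nu$ have cyclic stabilizers. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
The orbit determined by $\xi$ is compact if and only if $\beta(\G_\xi,\xi)$ is cocompact in $\fa$. In that case $\G\xi\cap K$ is finite, so $c_\xi$ is periodic. The stabilizers of $\xi$ and $c_\xi$ agree, because $\xi\mapsto c_\xi$ and $\pi$ are equivariant.

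Conversely, let $c\in\Sigma$ be periodic and let $\xi=\pi(c)$. The stabilizer of $c$ lies in $\G_\xi$. By Proposition \ref{prop:shadow}(a) and \eqref{eq:dense}, the positions of the elements of $\supp c$ are $D$-dense in $\fa$. Hence $\beta(\G_\xi,\xi)$ is cocompact, and $c=c_\xi$ by Theorem \ref{thm:planes}.
\end{proof}

\section{General lattices}\label{s:general}

We return to arbitrary $G$ and $\G$. The boxes are now replaced by sets defined through a recursion.

Let $K$ and $\rho$ be as in Section \ref{s:shadow}. Fix $\theta>0$ such that $10\theta$ is smaller than $\rho$, than the distance from $K_0$ to the complement of $K$, and than the injectivity radii of $\B^\pm$. Let $K_1$ be the closed $5\theta$-neighborhood of $K_0$. Choose $y_1,\dots,y_q\in\B^+$ so that the balls $B(y_i,\theta/2)$ cover $\B^+$, and put $B_i=B(y_i,\theta)$. Let $T$ be large in terms of these data, and write $\lambda=\lambda(T)$.

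Let $\E$ be the finite set of pairs $(s,j)$ such that $s$ is a $T$-step at some $(x,y)\in K_0$, with $s(x,y)=(x',y')\in K_0$ and $y'\in B(y_j,\theta/2)$. The sets $s^{-1}B(y_j,\theta/2)$ cover $\B^+$, by \eqref{eq:dense} and because $K_0$ projects onto $\B^+$. For $(s,j)\in\E$ the map $s^{-1}$ is $\lambda$-Lipschitz on $B(y_j,3\theta)\subset B(y',4\theta)$. Moreover,
\begin{equation}\label{eq:trap}
\zeta=(\tilde x,\tilde y)\in K,\quad s\tilde y\in B(y_j,3\theta)\quad\Longrightarrow\quad d(s\zeta,K_0)<4\theta .
\end{equation}
Indeed, $d(\tilde y,y)\le4\lambda\theta\le\rho$, so $(\tilde x,y)\in K^\rho$. By Lemma \ref{lem:step}(ii) we have $d(s\tilde x,x')<4\theta$ when $T$ is large.

Let $\E_i$ consist of the pairs $(s,j)\in\E$ for which $s^{-1}B(y_j,\theta/2)$ meets $B_i$. Define
\[
U_i^{(0)}=B(y_i,\theta/2),\qquad U_i^{(n+1)}=\bigcup_{(s,j)\in\E_i}s^{-1}U_j^{(n)},\qquad U_i=\bigcup_{n\ge0}U_i^{(n)}.
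\]
Since $U_i^{(1)}\supset B_i$, the sequence increases. For $\lambda<1/4$, induction shows that it stays in $B(y_i,2\theta)$. Thus the sets $U_i$ are open, and
\begin{equation}\label{eq:U}
B_i\subset U_i\subset B(y_i,2\theta),\qquad U_i=\bigcup_{(s,j)\in\E_i}s^{-1}U_j .
\end{equation}
The sets in the last union may overlap.

\begin{lem}\label{lem:tame}
For large $T$ the sets $U_i$ are tame.
\end{lem}
\begin{proof}
Let $\E_i'$ consist of the pairs $(s,j)\in\E_i$ for which $s^{-1}B(y_j,3\theta)$ is not contained in $B_i$. By \eqref{eq:U},
\[
\partial U_i\subset\bigcup_{(s,j)\in\E_i'}s^{-1}\partial U_j .
\]
For these pairs, the sets $s^{-1}B(y_j,3\theta)$ lie within $6\lambda\theta$ of the sphere $\partial B_i$. By Lemma \ref{lem:step}(iii), no point belongs to more than $Cq$ of them. So the sum of their volumes is $O(\lambda)$, with a constant independent of $T$.

Put $\varphi(t)=\max_im(\mathcal N_t(\partial U_i))$, and let $\Lambda\ge2$ be a Lipschitz constant on $\B^+$ for all $s$ occurring in $\E$. If $\Lambda t<\theta$, then
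\[
\mathcal N_t(s^{-1}\partial U_j)\subset s^{-1}\mathcal N_{\Lambda t}(\partial U_j),\qquad \mathcal N_{\Lambda t}(\partial U_j)\subset B(y_j,3\theta).
\]
The distortion bound in Lemma \ref{lem:step}(i) now gives $\varphi(t)\le C'\lambda\,\varphi(\Lambda t)$, with $C'$ independent of $T$. If $C'\lambda\le1/2$, then $\varphi(t)=O(t^\alpha)$ with $\alpha=\log2/\log\Lambda$.
\end{proof}

Write $U_j^+=U_j$, and let $U_i^-\subset\B^-$ be the sets given by the mirror construction. Let $\U$ be the family of those rectangles $U_i^-\times U_j^+$ that meet $K_1$, indexed by the pairs $(i,j)$. Its union $\Omega$ contains $K_1$, and $\U$ is adapted to $K$. Since the sets $U_i^-$ cover $\B^-$,
\begin{equation}\label{eq:read}
\text{for }(x,y)\in K_1,\text{ the type }\tau(x,y)\text{ determines }\{j:y\in U_j^+\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:shadow}, with $W_0$ consisting of $1$ and all the elements $s$ used in the two constructions. Take $\e$ so small that each element of $W_0$ sends $\e$-close points to $\theta/2$-close points.

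Let $c\in\Sigma$ and $\pi(c)=\xi=(x,y)$. For each $\g$ with $\g\xi\in K$, choose a local model $\eta_\g=(x_\g,y_\g)$ and put
\[
I(\g)=\{i:y_\g\in U_i^+\}.
\]
Suppose that $\g\xi\in K$, $(s,j)\in\E$ and $s\g y\in B(y_j,3\theta)$. By \eqref{eq:trap}, the points $s\g\xi$, $s\eta_\g$ and $\eta_{s\g}$ all lie in $K_1$. The last two have the same type $c(s\g)$. So \eqref{eq:read} gives
\begin{equation}\label{eq:transfer}
j\in I(s\g)\iff sy_\g\in U_j^+ .
\end{equation}

\noindent\textbf{(a) If $i\in I(\g)$, then $\g y\in\overline{U_i^+}$.} Let $e$ be the supremum of $d(\g y,U_i^+)$ over all $\g$ with $\g\xi\in K$ and all $i\in I(\g)$. For such $\g$ and $i$, \eqref{eq:U} provides $(s,j)\in\E_i$ with $sy_\g\in U_j^+$. Then $s\g y\in B(y_j,3\theta)$, and $j\in I(s\g)$ by \eqref{eq:transfer}. Therefore
\[
d(\g y,U_i^+)\le d(\g y,s^{-1}U_j^+)\le\lambda\,d(s\g y,U_j^+)\le\lambda e .
\]
It follows that $e=0$.

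\medskip
\noindent\textbf{(b) If $\g\xi\in K$ and $\g y\in U_i^+$, then $i\in I(\g)$.} We use induction on an integer $n$ with $\g y\in U_i^{(n)}$. If $n=0$, then $y_\g\in B_i\subset U_i^+$. If $n>0$, then $s\g y\in U_j^{(n-1)}$ for some $(s,j)\in\E_i$. We have $s\g\xi\in K$ by \eqref{eq:trap}, so $j\in I(s\g)$ by the induction hypothesis. By \eqref{eq:transfer} and \eqref{eq:U}, $y_\g\in s^{-1}U_j^+\subset U_i^+$.

\medskip
Now suppose that $\G y$ misses every $\partial U_j^+$ and that $\G x$ misses every $\partial U_i^-$. By Lemma \ref{lem:tame}, this excludes only a countable union of closed null sets. By (a), (b) and their mirrors, $\eta_\g$ and $\g\xi$ belong to the same rectangles whenever $\g\xi\in K$. So $c(\g)=\tau(\eta_\g)=c_\xi(\g)$ for these $\g$. For all other $\g$, both $c(\g)$ and $c_\xi(\g)$ are empty. Hence $c=c_\xi$.
\end{proof}

\section{Lattice structures}\label{s:lattice}

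In this section $\G$ is irreducible and $k\ge2$. We give $\G\backslash G$ its invariant probability measure, and write $(af)(\G g)=f(\G ga)$ for $a\in A$. Every irreducible lattice in $G$ has a strong spectral gap (see \cite{KeS} and the references in its introduction). Consequently, the action is exponentially mixing \cite[Section 3]{KM}: there are $C,\kappa,l>0$ such that for all smooth $\phi,\psi$ of mean zero,
\[
|\langle a\phi,\psi\rangle|\le Ce^{-\kappa|\log a|}\,\|\phi\|_{C^l}\|\psi\|_{C^l}.
\]

Call a function on $\G\backslash G$ \emph{tame} if it takes finitely many values, each on a tame set. Mollifying a tame function at scale $t$ changes it by $O(t^{\alpha/2})$ in $L^2$ and gives a function of $C^l$-norm $O(t^{-l})$. Taking $t$ to be a small power of $e^{-|\log a|}$, we see that for tame $\phi,\psi$ of mean zero there are $C',\kappa'>0$ with
\begin{equation}\label{eq:decay}
|\langle a\phi,\psi\rangle|\le C'e^{-\kappa'|\log a|}\qquad(a\in A).
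\end{equation}

\begin{prop}\label{prop:cob}
Let $f_a:\G\backslash G\to\Z$, $a\in A$, be tame functions, uniformly bounded for $a$ in compact sets, such that $f_{ab}=f_a+af_b$ almost everywhere for all $a,b$. Then for each $a\ne1$ there is $\chi\in L^2$ with $f_a=a\chi-\chi$.
\end{prop}
\begin{proof}
The mean $\bar f(a)$ of $f_a$ is additive and locally bounded, so it is linear in $\log a$. Given $a\ne1$, choose $b$ so that $\log a$ and $\log b$ are linearly independent. Put $\phi=f_a-\bar f(a)$ and $\psi=f_b-\bar f(b)$. The cocycle identity gives $b\phi-\phi=a\psi-\psi$.

By \eqref{eq:decay}, the series
\[
R_j=\sum_{i\in\Z}\langle a^ib^j\phi,\phi\rangle
\]
converges absolutely, and $R_j\to0$ as $j\to\infty$. The difference $R_{j+1}-R_j=\sum_i\langle a^ib^j(a\psi-\psi),\phi\rangle$ telescopes to zero. Hence $R_0=0$.

Put $\phi_N=\phi+a\phi+\dots+a^{N-1}\phi$. Then
\[
\|\phi_N\|_2^2=NR_0-\sum_{i\in\Z}\min(|i|,N)\,\langle a^i\phi,\phi\rangle,
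\]
which is bounded in $N$ by \eqref{eq:decay}. Since $a\phi_N-\phi_N=a^N\phi-\phi$, any weak limit point $\chi$ of the averages $-(\phi_1+\dots+\phi_N)/N$ is real and satisfies $\phi=a\chi-\chi$.

Because $f_a$ is integer-valued, $e^{2\pi i\chi}$ is an eigenfunction of $a$ with eigenvalue $e^{-2\pi i\bar f(a)}$. Mixing forces $\bar f(a)\in\Z$. This holds for every $a\ne1$, so the linear function $\bar f$ is zero. Thus $f_a=\phi=a\chi-\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nolattice}]
Suppose that $n$ is a lattice structure on $\Omega$. Cover $\G\backslash G$ by the injective images of finitely many small balls in $G$ that lie over $\Int\Omega$. Removing overlaps, we get a tame fundamental domain $\F\subset G$ such that $gMA\in\Omega$ for all $g\in\F$.

For $g\in\F$ and $a\in A$, define $\g(a,g)\in\G$ by the condition $\g(a,g)ga\in\F$, and put
\[
f_a(\G g)=n\bigl(\g(a,g),\,gMA\bigr)\in\Z^d.
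\]
For $a$ in a compact set, only finitely many elements $\g(a,g)$ occur. Tameness is preserved by translations and finite Boolean operations, and the part of $\F$ lying over a tame subset of $\X$ is tame. So, by (i) and (ii) of Definition \ref{def:lattice}, each coordinate of $f_a$ satisfies the hypotheses of Proposition \ref{prop:cob}.

Fix $a\ne1$. We obtain a measurable map $\chi:\G\backslash G\to\R^d$ with $f_{a^N}=a^N\chi-\chi$ for all $N\ge1$. By the Poincar\'e recurrence theorem, for almost every $g\in\F$ there are infinitely many $N$ with $|f_{a^N}(\G g)|\le1$. The elements $\g(a^N,g)$ leave every finite set as $N\to\infty$, since $\F$ is relatively compact. Hence $n(\,\cdot\,,gMA)$ takes some value infinitely often. This contradicts (iii).
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Put $a=\exp(TH)$. Let $g\in G$ represent the point $((x,y),0)$ of $G/M$, and put $g'=sga$. Then $g'$ represents a point of $K\times\{|t|\le D\}$. Thus
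\[
s=g'a^{-1}g^{-1},\qquad gMA=(x,y),\qquad g'MA=(x',y'),
\]
where $g$ and $g'$ lie in a compact set independent of $s$ and $T$. Below, ``bounded'' means contained in such a set.

(i) If $z\in B(y',\rho)$, then $(x',z)\in K^\rho$. So $g'^{-1}z$ lies in a fixed compact subset of the open cell of points opposite to $eP^-$. This cell is $N^-P^+/P^+$, where $N^-$ is the unipotent radical of $P^-$. In exponential coordinates on $N^-$, the element $a$ acts by a linear map whose norm tends to $0$ as $T\to\infty$. On compact sets these coordinates, as well as $g$ and $g'$, are uniformly bi-Lipschitz. Since $s^{-1}=gag'^{-1}$ and a linear map has constant Jacobian, (i) follows.

(ii) If $(z,y)\in K^\rho$, then $g^{-1}z$ lies in a fixed compact subset of the open cell of points opposite to $eP^+$. The element $a^{-1}$ contracts this cell linearly, and we conclude in the same way.

(iii) Fix $g_z$ in a bounded subset of $G$ with $g_zP^+=z$. If $sz\in B(y',\rho)$, then $sz=g'vP^+$ with $v\in N^-$ bounded. Hence $z=g(ava^{-1})P^+$, and $g\,ava^{-1}=g_zp$ with $p\in P^+$ bounded. It follows that
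\[
sg_za=g'v\,(a^{-1}p^{-1}a).
\]
Conjugation by $a^{-1}$ keeps bounded subsets of $P^+$ bounded, so $sg_za$ is bounded. If $s_1$ and $s_2$ are two such elements, then $s_1s_2^{-1}$ lies in a fixed finite subset of $\G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKU} A. Abrams, S. Katok, I. Ugarcovici, \emph{Reduction theory for Fuchsian groups with cusps}, arXiv:2507.16958.

\bibitem{AF} R. Adler, L. Flatto, \emph{Geodesic flows, interval maps, and symbolic dynamics}, Bull. Amer. Math. Soc. \textbf{25} (1991), 229--334.

\bibitem{AW} R. Adler, B. Weiss, \emph{Similarity of automorphisms of the torus}, Mem. Amer. Math. Soc. \textbf{98} (1970).

\bibitem{Bo} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. \textbf{95} (1973), 429--460.

\bibitem{BS} R. Bowen, C. Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES \textbf{50} (1979), 153--170.

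\bibitem{CP} M. Coornaert, A. Papadopoulos, \emph{Symbolic Dynamics and Hyperbolic Groups}, Lecture Notes in Math. 1539, Springer, 1993.

\bibitem{ES} M. Einsiedler, K. Schmidt, \emph{Markov partitions and homoclinic points of algebraic $\Z^d$-actions}, Proc. Steklov Inst. Math. \textbf{216} (1997), 259--279.

\bibitem{G} A. Gorodnik, \emph{Open problems in dynamics and related fields}, J. Mod. Dyn. \textbf{1} (2007), 1--35.

\bibitem{H} J. Hilgert, \emph{Quantum-classical correspondences for locally symmetric spaces}, arXiv:2303.00578.

\bibitem{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{K1} A. Katok, \emph{The special representation theorem for multi-dimensional group actions}, Ast\'erisque \textbf{49} (1977), 117--140.

\bibitem{K2} A. Katok, \emph{The Weyl chamber flow, sections, and speculations about reduction theory}, preliminary report, Amer. Math. Soc. meeting abstract 1047-37-446, 2009.

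\bibitem{KS} A. Katok, R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES \textbf{79} (1994), 131--156.

\bibitem{KU} S. Katok, I. Ugarcovici, \emph{Structure of attractors for boundary maps associated to Fuchsian groups}, Geom. Dedicata \textbf{191} (2017), 171--198.

\bibitem{KeS} D. Kelmer, P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $PSL(2,\R)$}, J. Eur. Math. Soc. \textbf{11} (2009), 283--313.

\bibitem{KM} D. Kleinbock, G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999), 451--494.

\bibitem{Moo} C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. \textbf{88} (1966), 154--178.

\bibitem{Moz} S. Mozes, \emph{Actions of Cartan subgroups}, Israel J. Math. \textbf{90} (1995), 253--294.

\bibitem{P} A. Pohl, \emph{Symbolic dynamics and transfer operators for Weyl chamber flows: a class of examples}, arXiv:2011.14098.

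\bibitem{R} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Si} Ya. Sinai, \emph{Construction of Markov partitions}, Funct. Anal. Appl. \textbf{2} (1968), 245--253.

\end{thebibliography}
\end{document}
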